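\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{\smallskip\noindent{\bf Proof: }}{\qquad\rule{2mm}{2mm}\smallskip}

\newcommand{\eps}{\epsilon}
\newcommand{\ee}{{\rm e}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\val}{{\rm val}}
\newcommand{\Inf}{{\rm Inf}}

\title{Coloring $k$-colorable graphs of bounded degree:\\
the Karger--Motwani--Sudan exponent cannot be lowered}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove two hardness results for $k$-colorable graphs on $n$ vertices whose
maximum degree is a large constant $\Delta$. Both use randomized reductions.
\begin{itemize}
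\item Assuming the Unique Games Conjecture, for every $k\ge 3$ it is NP-hard to
  find an independent set of size $C_k\,n/(\Delta^{1-2/k}\log^{1/k}\Delta)$,
  and hence to color the graph with $\Delta^{1-2/k}\log^{1/k}\Delta/C_k$
  colors. Up to the constant $C_k$, this is the size of the independent set
  found by the algorithm of Karger, Motwani and Sudan, as refined by Halperin,
  Nathaniel and Zwick.
\item With no conjecture, for every $k\ge 6$ the same holds with
  $\Delta^{1-4/(k-1)}\log^{2/(k-1)}\Delta$ in place of
  $\Delta^{1-2/k}\log^{1/k}\Delta$.
\end{itemize}
The graphs are exactly $k$-colorable, although we start from games with
imperfect completeness. We first transform a game so that its violated
constraints are sparse everywhere. In a random sparse graph built from the game
they then account for a small fraction of every cycle, and a theorem of Minty
turns an almost proper circular coloring into a proper $k$-coloring. The
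transformation of games may have other uses.
\end{abstract}

\section{Introduction}

\begin{table}[t]
\renewcommand{\arraystretch}{1.5}
\begin{center}
\begin{tabular}{||l|l|c|c|c|c|c|c||}\hline\hline
{\bf Result} & {\bf Conjecture used} & $k=3$ & $k=4$ & $k=5$ & $k=6$ & $k=7$ & $k=8$\\ \hline\hline
Algorithm \cite{KMS98,HNZ02} & none & $1/3$ & $1/2$ & $3/5$ & $2/3$ & $5/7$ & $3/4$\\ \hline
Hardness \cite{GS11} & satisfiable 2-to-1 & -- & -- & -- & -- & $1/3$ & $3/7$\\ \hline
Hardness, Theorem~\ref{T-uncond} & none & -- & -- & -- & $1/5$ & $1/3$ & $3/7$\\ \hline
Hardness, Theorem~\ref{T-main} & Unique Games & $1/3$ & $1/2$ & $3/5$ & $2/3$ & $5/7$ & $3/4$\\ \hline
\end{tabular}
\end{center}
\caption{\label{T-table} The exponent $x$ for which an independent set of size
about $n/\Delta^x$ in a $k$-colorable graph can be found, or is hard to find.}
\end{table}

Karger, Motwani and Sudan \cite{KMS98} use semidefinite programming to find, in
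a $k$-colorable graph with $n$ vertices and maximum degree $\Delta$, an
independent set of size about $n/\Delta^{1-2/k}$. Halperin, Nathaniel and Zwick
\cite{HNZ02} sharpen the guarantee to
\begin{equation}\label{E-hnz}
\Omega\Bigl(\frac{n}{\Delta^{1-2/k}\log^{1/k}\Delta}\Bigr)\;.
\end{equation}
Repeating the algorithm colors half of the vertices with
$O(\Delta^{1-2/k}\log^{1/k}\Delta)$ colors, and all of them with $O(\log n)$
times as many. Halperin {\em et al.} ask whether more than a logarithmic factor
can be gained. When $\Delta$ is a large enough power of $n$ it can. This was
shown by Arora, Chlamt\'a\v{c} and Charikar \cite{ACC06}, and recent work
\cite{BHL26,DKYY26} has brought the number of colors for $k=3$ down to
$O(n^{0.1537})$. As a function of $\Delta$ alone, the bound has not moved.
Feige, Langberg and Schechtman \cite{FLS04} show that the exponent $1-2/k$ is
right for vector $k$-colorable graphs, but this limits only one relaxation.

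On the side of hardness, Dinur, Mossel and Regev \cite{DMR09} show that Khot's
Unique Games Conjecture \cite{Kho02} makes it hard to find large independent
sets in {\em almost\/} 3-colorable graphs. Combining their method with random
sparsification, as in Austrin, Khot and Safra \cite{AKS11}, leads to the
exponent $1-2/k$ for almost $k$-colorable graphs. Graphs that are exactly
$k$-colorable are a different matter. A satisfiable unique game is easy to
solve, and so reductions to such graphs have started from other games, which are
conjectured to be hard even when satisfiable \cite{DMR09,GS20,BKLM21}. The work
closest to ours is that of Guruswami and Sinop \cite{GS11}. Assuming that
satisfiable 2-to-1 games are hard, they obtain, for $k\ge 7$, the exponent
$1-c/(k-1)$ with $c\le 4$. Very recently Fei, Minzer and Wang \cite{FMW26}
proved that satisfiable 4-to-1 games are hard. They deduce that no constant
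number of colors suffices to color 3-colorable graphs efficiently, unless
${\rm P}={\rm NP}$. A stronger statement, about independent sets, appears in
\cite{OAI26}. These results do not determine the dependence on $\Delta$.

We show that, under the Unique Games Conjecture in its usual form,
(\ref{E-hnz}) is optimal up to a constant factor for every $k\ge 3$
(Theorem~\ref{T-main}). This includes the power of the logarithm, and it answers
the question of \cite{HNZ02} in the negative for bounds that depend only on
$\Delta$. Any proof of the conjecture makes the result unconditional. Our
reduction can also start from the 2-to-1 theorem with imperfect completeness
\cite{KMS17,DKKMS18,KMS23}. It then gives the exponent $1-4/(k-1)$ for all
$k\ge 6$, with no conjecture (Theorem~\ref{T-uncond}). See Table~\ref{T-table}.
In particular, 6-colorable graphs are hard to color with any constant number of
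colors, and the arc graph reduction of \cite{KOWZ23} replaces 6 by 3. Under
randomized reductions, the coloring theorem of \cite{FMW26,OAI26} thus follows
already from the imperfect form of the 2-to-1 theorem.

The main difficulty is to get rid of the imperfect completeness. A labeling that
satisfies $1-\eps$ of the constraints of a game may fail completely on a small
region, and the part of the graph that lies over this region may need many
colors. We deal with this in three steps. First, we transform the game so that
no such region exists. Second, we place the colors on a circle and design a test
whose edges are slightly longer than a $k$-coloring requires, at almost no cost
in its smallest eigenvalue. Third, we sample a sparse graph, in which the edges
that come from violated constraints form a small fraction of {\em every\/}
cycle. The spare length of the other edges then makes up for them.

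Section~\ref{S-games} gives the transformation of games.
Section~\ref{S-minty} describes the coloring criterion of Minty and the tests
that exploit it. Section~\ref{S-long} extends the long code analysis of Dinur
{\em et al.} \cite{DMR09} to these tests, and Section~\ref{S-red} assembles the
reduction. Section~\ref{S-concl} lists some questions that remain. Two Gaussian
computations are left to the appendices.

\section{Games with sparse violations}\label{S-games}

A {\em $d$-to-1 game\/} $\Psi$ has disjoint vertex sets $W$ and $V$, label sets
$\Sigma_W$ and $\Sigma_V$, and a multiset of constraints $e=(w,v,\pi)$, where
$w\in W$, $v\in V$ and $\pi:\Sigma_V\to\Sigma_W$ is exactly $d$-to-1. Vertices
that lie in no constraint are discarded. A labeling $\psi$ satisfies $e$ if
$\pi(\psi(v))=\psi(w)$. The value $\val(\Psi)$ is the largest fraction of the
constraints satisfied by a labeling. We often specify the multiset by saying how
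to draw a uniformly random member of it. Consider the following statement:
\begin{quote}
$H(d)$: For every $\eps>0$ there are label sets for which it is NP-hard to
distinguish $d$-to-1 games of value at least $1-\eps$ from those of value at
most $\eps$.
\end{quote}
The statement $H(1)$ is the Unique Games Conjecture \cite{Kho02}, and $H(2)$ is
a theorem \cite{KMS17,DKKMS18,KMS23}.\footnote{Both are often stated for
weighted games. Rounding the weights gives a multiset of polynomial size and
changes the value by an arbitrarily small amount.}

\begin{definition}
A set of constraints is {\em $\eps$-sparse\/} if each of its members can be
charged to one of its two endpoints, so that every vertex is charged at most an
$\eps$ fraction of the constraints that contain it.
\end{definition}

\begin{theorem}\label{T-sparse}
For every $\eps>0$ there are $\eps_0>0$ and a polynomial time map from $d$-to-1
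games $\Psi$ to $d$-to-1 games $\Psi'$, which enlarges the label sets by a
constant factor, such that:
\begin{enumerate}
\item If $\val(\Psi)\ge 1-\eps_0$, then some labeling of $\Psi'$ violates only
  an $\eps$-sparse set of constraints.
\item If $\val(\Psi)\le\eps_0$, then $\val(\Psi')\le\eps$.
\end{enumerate}
\end{theorem}

The idea is to play many copies of the game and to answer only in the first copy
whose vertex is safe, a rule familiar from min-wise hashing \cite{Bro97}. For
this we need a set of safe vertices with a sparse boundary. A game need not have
one, but it acquires one once each vertex carries a counter that moves on many
scales.

\begin{lemma}\label{L-safe}
For every $0<\delta<1$ there are $\eps_0>0$ and a polynomial time map
$\Psi\mapsto\Psi_1$, which keeps $d$ and the label sets, such that
$\val(\Psi_1)\le\val(\Psi)$. If $\val(\Psi)\ge1-\eps_0$, then $\Psi_1$ has a
labeling and a set of {\em safe\/} vertices with the following properties:
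\begin{enumerate}
\item[(a)] In at least half of the constraints both endpoints are safe.
\item[(b)] The constraints that have a safe endpoint, and that are violated or
  have an unsafe endpoint, form a $2\delta$-sparse set.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $L=\lceil16/\delta\rceil$, $R=2^L$ and $\eps_0=\frac12(\delta/3)^R$. Draw
$z$ uniformly from $\{0,\ldots,R-1\}$, draw $i$ uniformly from $\{1,\ldots,L\}$,
and obtain $z'$ by redrawing the $i$ lowest bits of $z$. The pair $(z,z')$ is
symmetric. We can have $z'=t$ only if $2^i\ge|t-z|+1$, so
\begin{equation}\label{E-counter}
\Pr[z'=t\mid z]\;\le\;\frac{2}{L\,(|t-z|+1)}\;.
\end{equation}
A random constraint of $\Psi_1$ is $((w,z),(v,z'),\pi)$, where $(w,v,\pi)$ is a
random constraint of $\Psi$, independent of $(z,z')$. By fixing $z$ and $z'$ we
see that $\val(\Psi_1)\le\val(\Psi)$.

Suppose that $\psi$ violates at most $\eps_0$ of the constraints of $\Psi$. Give
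$(u,z)$ the label $\psi(u)$. Let $U_0=W\cup V$. Call a constraint of $\Psi$
{\em $i$-bad\/} if it is violated or has an endpoint outside $U_i$, and let
$U_{i+1}$ consist of the vertices at which at most a $\delta$ fraction of the
constraints is $i$-bad. Note that $U_{i+1}\subseteq U_i$. Let $b_i$ be the
fraction of $i$-bad constraints. By Markov's inequality, each endpoint of a
random constraint lies outside $U_{i+1}$ with probability at most $b_i/\delta$.
Thus $b_{i+1}\le b_0+2b_i/\delta\le3b_i/\delta$, and $b_R\le\frac12$.

Let $h(u)$ be the largest $i\le R$ with $u\in U_i$, and call $(u,z)$ safe if
$z<h(u)$. If $h(u)=R$ then $(u,z)$ is safe for all $z$, which proves (a). To
prove (b), consider a constraint of the kind described there, with endpoints
$(u,z)$ and $(u',z')$.

Suppose first that it is violated or that $|h(u)-h(u')|\ge2$. Charge it to an
endpoint with the larger $h$, say $(u,z)$. As some endpoint is safe,
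$h(u)\ge1$. The underlying constraint of $\Psi$ is then $(h(u)-1)$-bad. Since
$u\in U_{h(u)}$, such charges amount to at most a $\delta$ fraction of the
constraints at $(u,z)$.

Otherwise $|h(u)-h(u')|\le1$ and exactly one endpoint is safe. The numbers
$y=z-h(u)+\frac12$ and $y'=z'-h(u')+\frac12$ then have opposite signs. Charge
the constraint to an endpoint with the larger absolute value, say $(u,z)$, and
let $r=|y|$, which depends only on this endpoint. We have $r\le|y-y'|\le2r$, so
$r-1\le|z-z'|\le2r+1$. At most $2(r+3)$ values of $z'$ satisfy this. By
(\ref{E-counter}), their total probability is at most
$4(r+3)/(L\max\{r,1\})\le16/L\le\delta$.
\end{proof}

\begin{proof}{\bf (of Theorem~\ref{T-sparse})}\quad
We may assume that $\eps<1$ is rational. Let $\eta=\eps/3$, choose $s$ with
$(1-\eta/2)^s\le\eps/3$, and apply Lemma~\ref{L-safe} with $\delta=\eps/(6s)$.
Decrease $\eps_0$, if necessary, so that $\eps_0\le\eps/(3s)$.

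To draw a constraint of $\Psi'$, draw $s$ independent constraints
$(w_j,v_j,\pi_j)$ of $\Psi_1$. Independently for each $j$, with probability
$\eta$, {\em replace\/} $v_j$ by the $V$-endpoint of a fresh random constraint.
The endpoints of the new constraint are ${\bf w}=(w_1,\ldots,w_s)$ and
${\bf v}=(v_1,\ldots,v_s)$. The label sets are $[s]\times\Sigma_W$ and
$[s]\times\Sigma_V$, and the map is $(j,a)\mapsto(j,\pi_j(a))$, which is
$d$-to-1. The set of replaced coordinates is independent of ${\bf w}$, and it is
also independent of ${\bf v}$.

Fix any labeling of $\Psi'$. The coordinate named in the label of ${\bf w}$ is
replaced with probability $\eta$. For each $j$, the probability that the
constraint is satisfied, that $j$ is named and that $j$ is not replaced is at
most $\val(\Psi_1)$, as we see by fixing all the other coordinates. Hence
$\val(\Psi')\le\eta+s\,\val(\Psi)$, which proves the second part.

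For the first part, let $\psi$ be the labeling given by Lemma~\ref{L-safe}. For
a tuple ${\bf u}$, let $j({\bf u})$ be the first index at which it has a safe
vertex, or $\infty$ if there is none. Label ${\bf u}$ by
$(j({\bf u}),\psi(u_{j({\bf u})}))$, or arbitrarily if $j({\bf u})=\infty$.
Consider a violated constraint and let $j=\min\{j({\bf w}),j({\bf v})\}$.
\begin{itemize}
\item If $j=\infty$, charge the constraint to ${\bf w}$. Given ${\bf w}$, the
  $v_i$ are independent, and by (a) each is safe with probability at least
  $\eta/2$. These charges amount to a fraction of at most $(1-\eta/2)^s$.
\item If $j<\infty$ and coordinate $j$ was replaced, charge it to an endpoint
  that attains the minimum. These charges amount to at most $\eta$.
\item If $j<\infty$ and coordinate $j$ was not replaced, then $(w_j,v_j,\pi_j)$
  has a safe endpoint. If both of its endpoints are safe, then
  $j({\bf w})=j({\bf v})=j$, and so it is violated. In either case it belongs to
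  the sparse set of (b), and we charge the side that is charged there. Summing
  over the $s$ coordinates, these charges amount to at most $2\delta s$.
\end{itemize}
Each of the three fractions is at most $\eps/3$.
\end{proof}

\section{The coloring criterion of Minty and tests with slack}\label{S-minty}

Minty \cite{Min62} characterizes the $k$-colorable graphs as follows:

\begin{theorem}[\cite{Min62}]\label{T-minty}
A graph is $k$-colorable if and only if it has an orientation in which every
cycle of length $\ell$ has at least $\ell/k$ edges in each of its two
directions.
\end{theorem}

Call two elements of $\Z_{kq}$ {\em far\/} if their cyclic distance is at least
$q+1$. Distance $q$ would be enough to give a $k$-coloring, by cutting the
circle into $k$ arcs. The extra unit lets us tolerate some errors.

\begin{lemma}\label{L-cycles}
Let $c$ map the vertices of a graph $G$ to $\Z_{kq}$. Call an edge {\em short\/}
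if the images of its ends are not far. If in every cycle of $G$ at most a
$1/(q+1)$ fraction of the edges is short, then $G$ is $k$-colorable.
\end{lemma}

\begin{proof}
View $c$ as taking values in $\{0,\ldots,kq-1\}$, and orient each edge toward
the larger value, breaking ties arbitrarily. Traverse a cycle of length $\ell$
in either direction, and suppose that $b$ edges point backward. Assign to each
step the change in $c$, plus $kq$ if the edge points backward. These numbers sum
to $bkq$. All of them are nonnegative, and those of edges that are not short are
at least $q+1$. Hence $bkq\ge(q+1)(\ell-\frac{\ell}{q+1})=q\ell$, and
Theorem~\ref{T-minty} applies.
\end{proof}

\begin{definition}
A {\em $(k,d,\rho)$-test\/} consists of an integer $q$, a set
$\Omega\subseteq\Z_{kq}$ and a symmetric Markov chain $T$ on $\Omega^d$, with
rational entries, such that:
(i) if $T(x,x')>0$, then every entry of $x$ is far from every entry of $x'$;
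(ii) the eigenvalue $1$ of $T$ is simple, and all its eigenvalues are greater
than $-\rho$.
\end{definition}

The random walk on $K_k$ has smallest eigenvalue $-1/(k-1)$, but it has no
slack. The next lemma shows that slack is almost free. It is related to the
computation of the Lov\'asz number of circular graphs in \cite{BPT13}. As in
Lemma~\ref{L-safe}, we spread a step over many scales.

\begin{lemma}\label{L-test1}
There is a $(k,1,\rho)$-test for every $k\ge3$ and $\rho>\frac1{k-1}$.
\end{lemma}

\begin{proof}
Let $L\ge2$ be large, $q=2^L$ and $\Omega=\Z_{kq}$. Draw $i$ uniformly from
$\{0,\ldots,L-1\}$, then $\xi$ uniformly from $\{2^i,\ldots,2^{i+1}-1\}$, and
independently $j$ uniformly from $\{1,\ldots,k-1\}$. A step of $T$ adds $jq+\xi$
if $j<k/2$, adds $jq-\xi$ if $j>k/2$, and adds $jq\pm\xi$, with a random sign,
if $j=k/2$. The chain is symmetric. As $1\le\xi<q$, each step lies between $q+1$
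and $(k-1)q-1$, which gives (i). Both $q+1$ and $q+2$ are possible steps, so the
chain is irreducible.

Write $e(x)=\ee^{2\pi\sqrt{-1}\,x}$. The eigenvalues are the expectations
$\lambda_t$ of $e(t\cdot{\rm step}/(kq))$, for $t\in\Z_{kq}$. Let $u$ be the
distance from $t/(kq)$ to the nearest integer. Given $i$, the expectation of
$e(\pm t\xi/(kq))$ is within $4\pi2^iu$ of $1$. It is also a geometric sum, of
absolute value at most $1/(2^{i+1}u)$. Use the first bound when $2^iu\le1$ and
the second otherwise. Summed over $i$, the errors are at most $8\pi+1<27$. So,
for either sign, the expectation of $e(\pm t\xi/(kq))$ is within $27/L$ of
$\omega_t\in[0,1]$, the fraction of the $i$ with $2^iu\le1$. It follows that
$\lambda_t$ is within $27/L$ of
$$\frac{\omega_t}{k-1}\sum_{j=1}^{k-1}e(tj/k)\;\ge\;-\frac1{k-1}\;,$$
and (ii) holds once $L$ is large.
\end{proof}

For $d=2$ we obtain the slack by giving up one color. Chains on disjoint pairs
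of colors were introduced in \cite{DMR09}.

\begin{lemma}\label{L-test2}
There is a $(k,2,\rho)$-test for every $k\ge6$ and $\rho>\frac2{k-3}$.
\end{lemma}

\begin{proof}
Let $q=k-1$ and let $\Omega$ consist of the $q$ multiples of $k$ in $\Z_{kq}$.
Distinct elements of $\Omega$ are far. Let $T_0$ move from $(a,a)$ to a random
$(b,b)$ with $b\ne a$, and from $(a,b)$, where $a\ne b$, to a random pair of
distinct elements outside $\{a,b\}$. Its nonzero eigenvalues are those of the
walks on $K_q$ and on the Kneser graph of pairs, namely $1$, $-\frac1{q-1}$,
$-\frac2{q-2}$ and $1/\binom{q-2}{2}$. Let $T_1$ move between $(a,a)$ and
$(b,c)$, for all distinct $a,b,c$, with probability $\frac1{(q-1)(q-2)}$ in each
direction. With the remaining probability, a pair of distinct elements moves as
in $T_0$. Then $T_1$ is symmetric and irreducible, and we take
$T=(1-\eta)T_0+\eta T_1$ for a small rational $\eta>0$.
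\end{proof}

\section{The long code analysis of Dinur, Mossel and Regev and its extension}
\label{S-long}

For $0<\rho<1$, let $X,Y$ be standard normal variables with correlation $-\rho$,
and let
$$\Gamma_\rho(\beta)=\Pr[X\ge t\ {\rm and}\ Y\ge t]\;,\quad{\rm where}\quad
\Pr[X\ge t]=\beta\;.$$
This is the probability that the algorithm of \cite{KMS98} selects both ends of
an edge. We need the following facts, which are proved in Appendix~\ref{A-gamma}.
The lower bound is essentially the one used in \cite{HNZ02} to show that the
analysis given there is tight.

\begin{lemma}\label{L-gamma}
The function $\Gamma_\rho$ is increasing, convex and 2-Lipschitz on $[0,1]$, and
$\Gamma_\rho(0)=0$. With $\sigma=\rho/(1-\rho)$, there is $c_\rho>0$ such that
$\Gamma_\rho(\beta)\ge c_\rho\,\beta^{2+2\sigma}\ln^\sigma(\ee/\beta)$ for
$0<\beta\le1$.
\end{lemma}

Let $S$ be a finite set with the uniform measure, and let
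$\phi_0=1,\phi_1,\ldots$ be an orthonormal basis of the real functions on $S$.
Expand $g:S^r\to\mathbb{R}$ as
$\sum_\alpha\hat g(\alpha)\prod_i\phi_{\alpha_i}(x_i)$, and let $|\alpha|$ be
the number of nonzero entries of $\alpha$. The low degree influence
$\Inf_i^{\le m}(g)$ is the sum of $\hat g(\alpha)^2$ over all $\alpha$ with
$\alpha_i\ne0$ and $|\alpha|\le m$. It does not depend on the basis, and it is
convex in $g$. If $g$ takes values in $[0,1]$, then each influence is at most
$1$ and their sum is at most $m$.

\begin{theorem}\label{T-stab}
Let $0<\rho<1$, and let $T$ be a symmetric Markov chain on $S$ whose eigenvalue
$1$ is simple and whose eigenvalues are all greater than $-\rho$. For every
$\zeta>0$ there are $m$ and $\tau>0$ such that, for every $r$, every
$g:S^r\to[0,1]$ with $\max_i\Inf_i^{\le m}(g)\le\tau$ satisfies
$$\langle g,T^{\otimes r}g\rangle\;\ge\;\Gamma_\rho(\E g)-\zeta\;.$$
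\end{theorem}

Dinur {\em et al.} \cite{DMR09} prove such a bound, for two functions, when all
the nontrivial eigenvalues are at most $\rho$ in absolute value. Our tests also
have eigenvalues close to $1$. These do no harm as long as the same function
appears on both sides. The proof is in Appendix~\ref{A-stab}.

We now compose a $d$-to-1 game $\Psi$ with a $(k,d,\rho)$-test, in the manner of
\cite{KKMO07,DMR09}. A {\em type\/} is a pair $(v,y)$ with $v\in V$ and
$y\in\Omega^{\Sigma_V}$. For a constraint $e=(w,v,\pi)$ and
$x\in(\Omega^d)^{\Sigma_W}$, define $x^e\in\Omega^{\Sigma_V}$ by writing the $d$
entries of each $x_i$ on the $d$ labels of $\pi^{-1}(i)$, in a fixed order. Let
$\nu$ be the distribution of the pair of types $(a,b)$ drawn as follows:
\begin{enumerate}
\item Let $w$ be the $W$-endpoint of a random constraint. Draw two independent
  random constraints $e=(w,v,\pi)$ and $e'=(w,v',\pi')$ that contain $w$.
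\item Draw a uniform $x\in(\Omega^d)^{\Sigma_W}$, and obtain $x'$ by letting
  each $x_i$ take an independent step of $T$.
\item Let $a=(v,x^e)$ and $b=(v',(x')^{e'})$.
\end{enumerate}
The distribution $\nu$ is symmetric. We denote its marginal by $\mu$, and take
norms of functions of types in $L_2(\mu)$. Note that $x^e$ is uniform and
independent of $(e,e')$, and that the same is true of $(x')^{e'}$.

\begin{lemma}\label{L-yes}
Suppose that some labeling of $\Psi$ violates only an $\eps$-sparse set of
constraints. Then there is a map $c$ from types to $\Z_{kq}$ such that, for all
real functions $f,f'$ of types,
$$\E_{(a,b)\sim\nu}\bigl[\,|f(a)f'(b)|\cdot{\bf 1}\{c(a),c(b)\mbox{ are not far}\}\bigr]
\;\le\;4\sqrt\eps\,\|f\|\,\|f'\|\;.$$
\end{lemma}

\begin{proof}
Let $\psi$ be the labeling and put $c(v,y)=y_{\psi(v)}$. If $e$ and $e'$ are
both satisfied, then $c(a)$ is an entry of $x_{\psi(w)}$ and $c(b)$ is an entry
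of $x'_{\psi(w)}$, so they are far. Otherwise one of four events occurs: $e$ is
charged to $v$ or to $w$, or $e'$ is charged to $v'$ or to $w$.

Given $a$, the constraint $e$ is uniform among those at $v$. Thus the first
event $F$ has $\Pr[F\mid a]\le\eps$, and by Cauchy--Schwarz it contributes at
most $(\E[f(a)^2{\bf 1}_F])^{1/2}\|f'\|\le\sqrt\eps\,\|f\|\,\|f'\|$. Given $b$
and $w$, the constraint $e$ is uniform among those at $w$. Thus the second event
has probability at most $\eps$ given $b$, and it obeys the same bound. The other
two events are symmetric to these.
\end{proof}

\begin{lemma}\label{L-no}
For every $\zeta>0$ there is $\eps>0$, depending only on $\zeta$ and the test,
such that if $\val(\Psi)\le\eps$, then every set $A$ of types has
$\nu(A\times A)\ge\Gamma_\rho(\mu(A))-\zeta$.
\end{lemma}

\begin{proof}
Take $m$ and $\tau$ from Theorem~\ref{T-stab}, with $S=\Omega^d$ and error
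$\zeta/2$. Let $f_v(y)={\bf 1}\{(v,y)\in A\}$, and let $g_w(x)$ be the average
of $f_v(x^e)$ over the constraints $e=(w,v,\pi)$ at $w$. Then
$$\nu(A\times A)=\E_w\langle g_w,T^{\otimes\Sigma_W}g_w\rangle\quad,\quad
\mu(A)=\E_w\,\E g_w\;.$$
Call $w$ {\em structured\/} if $\Inf_i^{\le m}(g_w)>\tau$ for some $i$, and in
that case give it the label $i$. By convexity, for at least a $\tau/2$ fraction
of the constraints $e$ at $w$, the function $x\mapsto f_v(x^e)$ has influence at
least $\tau/2$ at $i$. This influence is at most
$\sum_{j\in\pi^{-1}(i)}\Inf_j^{\le dm}(f_v)$, so some $j\in\pi^{-1}(i)$ has
$\Inf_j^{\le dm}(f_v)\ge\tau/(2d)$. Each $v$ has at most $2d^2m/\tau$ labels $j$
with this property. Give it one of them at random, or any label if there is
none. We conclude that
$\val(\Psi)\ge\Pr[w\mbox{ is structured}]\cdot\tau^2/(4d^2m)$.

With $\eps=\zeta\tau^2/(8d^2m)$, the vertex $w$ is therefore structured with
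probability at most $\zeta/2$. Theorem~\ref{T-stab} applies to the other
vertices, so $\nu(A\times A)\ge\E_w\Gamma_\rho(\E g_w)-\zeta$. The lemma follows
from the convexity of $\Gamma_\rho$.
\end{proof}

\section{The combined reduction}\label{S-red}

Fix $k$, $d$ and $0<\rho<1$ such that a $(k,d,\rho')$-test exists for every
$\rho'>\rho$. Let $\Delta$ be a large constant, and put
$$D=\frac{\Delta}{100}\;,\quad\sigma=\frac{\rho}{1-\rho}\;,\quad
\theta=\frac{1+\sigma}{1+2\sigma}\;,\quad
\beta_0=C_0\,D^{-\frac1{1+2\sigma}}(\ln D)^{-\frac{\sigma}{1+2\sigma}}\;,$$
where $C_0$ is a large constant that depends only on $\rho$. The last two steps
of the reduction follow Erd\H{o}s's construction of graphs of large girth and
chromatic number \cite{Erd59}.

\medskip\hrule\medskip
\noindent{\bf Reduction {\sc Sparse-Color}:}\\[3pt]
{\bf Input:} A $d$-to-1 game of value at least $1-\eps_0$ or at most $\eps_0$,
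with $\eps_0$ as in step~2.\\
{\bf Output:} A graph $G$ of maximum degree at most $\Delta$.
\begin{enumerate}
\item Let $\zeta=\Gamma_\rho(\beta_0)/4$. By uniform continuity, choose
  $\rho<\rho'<1$ with $\Gamma_{\rho'}\ge\Gamma_\rho-\zeta$ on $[0,1]$. Choose a
  $(k,d,\rho')$-test $(q,\Omega,T)$.
\item Choose $\eps>0$ so small that Lemma~\ref{L-no} holds for this test with
  error $\zeta$, and that
  \begin{equation}\label{E-eps}
  2D\,(4\sqrt\eps)^{1/(q+1)}\le\tfrac14\;.
  \end{equation}
  Theorem~\ref{T-sparse} supplies $\eps_0$, and turns the input into a game
  $\Psi$.
\item Compose $\Psi$ with the test to get $\nu$ and $\mu$. Let $N_0$ be the
  number of constraints of $\Psi$ times $|\Omega|^{|\Sigma_V|}$. Every $\mu(a)$
  is a positive multiple of $1/N_0$, so there are at most $N_0$ types.
\item Let $N=N_0^K$, where $K$ is a large constant that depends on $\Delta$.
  Create a class $B_a$ of $\mu(a)N$ vertices for each type $a$. Join distinct
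  vertices $u\in B_a$ and $u'\in B_b$, independently, with probability
  $$P_{uu'}=\frac{D\,\nu(a,b)}{N\mu(a)\mu(b)}\;\le\;\frac{DN_0}{N}\;.$$
  Call the resulting graph $G_0$.
\item Let $\ell_0=\lceil\log_2N_0\rceil+4$. Delete every vertex that, in $G_0$,
  has degree greater than $\Delta$ or lies on a cycle of length at most
  $\ell_0$. Output the remaining graph $G$.
\end{enumerate}
\hrule\medskip

All the choices in steps 1 and 2 are constants, so the reduction runs in
randomized polynomial time. We let the formula in step~4 define the diagonal of
the $N\times N$ matrix $P$ as well. This matrix is symmetric and nonnegative,
its rank is at most $N_0$, and its row sums are $D$. In particular $\|P\|=D$.

\begin{lemma}\label{L-size}
With probability at least $0.97$, the graph $G$ has at least $N/2$ vertices.
\end{lemma}

\begin{proof}
The expected degree of a vertex is at most $D$, so it exceeds $\Delta$ with
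probability at most $1/100$. The expected number of vertices on cycles of length
at most $\ell_0$ is at most
$\sum_{\ell\le\ell_0}{\rm tr}\,P^\ell\le2N_0D^{\ell_0}$, which is less than
$N/1000$ when $K$ is large. Now apply Markov's inequality.
\end{proof}

\begin{lemma}\label{L-complete}
If the input has value at least $1-\eps_0$, then $G$ is $k$-colorable with
probability at least $0.99$.
\end{lemma}

\begin{proof}
Theorem~\ref{T-sparse} and Lemma~\ref{L-yes} give a map $c$, which we extend to
vertices through their types. Let $Q$ be obtained from $P$ by keeping only the
entries of pairs whose images are not far. Like $P$, it is constant on each
block $B_a\times B_b$. Let $y,y'\in\mathbb{R}^N$, and let $f(a)$ and $f'(a)$ be
their averages on $B_a$. Then $N\|f\|^2\le|y|^2$ and $N\|f'\|^2\le|y'|^2$, so by
Lemma~\ref{L-yes},
$$y^{\sf T}Qy'=DN\,\E_\nu\bigl[f(a)f'(b)\,{\bf 1}\{c(a),c(b)\mbox{ are not far}\}\bigr]
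\le4\sqrt\eps\,D\,|y|\,|y'|\;.$$
That is, $\|Q\|\le4\sqrt\eps\,D$.

Fix a length $\ell$ and a set of $t>\ell/(q+1)$ positions. The expected number
of $\ell$-cycles of $G_0$ with short edges in these positions is at most the
trace of a product of $t$ copies of $Q$ and $\ell-t$ copies of $P$. This product
has rank at most $N_0$, so its trace is at most $N_0D^\ell(4\sqrt\eps)^t$. There
are at most $2^\ell$ sets of positions. By (\ref{E-eps}), the expected number of
$\ell$-cycles in which more than a $1/(q+1)$ fraction of the edges is short is
at most $N_04^{-\ell}$. The sum of these bounds over $\ell>\ell_0$ is less than
$1/100$, and $G$ has no shorter cycles. The claim now follows from
Lemma~\ref{L-cycles}.
\end{proof}

A plain union bound over all sets of a given size would lose a power of
$\log\Delta$ in the next lemma. We avoid the loss by passing to a subset that
has the same density in every class it meets.

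\begin{lemma}\label{L-sound}
If the input has value at most $\eps_0$, then with probability at least $0.99$
the graph $G_0$ has no independent set of size $\beta_0N/(1-\theta)$ or more.
\end{lemma}

\begin{proof}
Write $\Gamma=\Gamma_\rho$. By Theorem~\ref{T-sparse}, Lemma~\ref{L-no} and
step~1, every set $A$ of types with $\mu(A)\ge\beta_0$ has
\begin{equation}\label{E-dense}
\nu(A\times A)\;\ge\;\Gamma(\mu(A))-2\zeta\;\ge\;\tfrac12\Gamma(\mu(A))\;.
\end{equation}

\begin{claim}\label{C-calc}
If $0<p\le1$ and $\beta_0p^{-\theta}\le\beta\le1$, then
$Dp\,\Gamma(\beta)\ge16\,\beta\ln(\ee/p)$.
\end{claim}

Indeed, let $\beta_1=\beta_0p^{-\theta}$. Then
$\ln(\ee/\beta_0)=\ln(\ee/\beta_1)+\theta\ln(1/p)\le\ln(\ee/\beta_1)\ln(\ee/p)$.
By convexity, $\Gamma(\beta)/\beta\ge\Gamma(\beta_1)/\beta_1$. Using
Lemma~\ref{L-gamma} and $\theta(1+2\sigma)=1+\sigma$, we get
$$\frac{Dp\,\Gamma(\beta)}{\beta\ln(\ee/p)}\;\ge\;
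c_\rho\cdot D\beta_0^{1+2\sigma}\ln^\sigma(\ee/\beta_0)\cdot
\frac{1}{p^\sigma\ln^{1+\sigma}(\ee/p)}\;.$$
The last factor is bounded below on $(0,1]$ by a positive constant that depends
only on $\sigma$. The middle factor tends to
$C_0^{1+2\sigma}(1+2\sigma)^{-\sigma}$ as $D\to\infty$. So the claim holds if
$C_0$, and then $\Delta$, are large enough.

Let $I$ be any set of at least $\beta_0N/(1-\theta)$ vertices, and let $A_p$ be
the set of types $a$ with $|I\cap B_a|\ge p|B_a|$. We have
$$\int_0^1\mu(A_p)\,dp=\frac{|I|}{N}\ge\int_0^1\beta_0p^{-\theta}\,dp\;,$$
so $\mu(A_p)\ge\beta_0p^{-\theta}$ for some $0<p\le1$. In particular
$p\ge p_0=\beta_0^{1/\theta}$. Put $A=A_p$ and $\beta=\mu(A)$. Then $I$ contains
a set $J$ that has exactly $\lceil p|B_a|\rceil$ vertices in $B_a$ for each
$a\in A$, and no other vertices. It suffices to show that, with probability at
least $0.99$, no set $J$ of this form is independent.

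By (\ref{E-dense}) and Claim~\ref{C-calc}, the expected number of edges inside
$J$ is at least
$$\frac{DN}{2}\,p^2\,\nu(A\times A)-\frac{DN_0}2\;\ge\;
4N\beta p\ln(\ee/p)-\frac{DN_0}2\;,$$
where the subtracted term accounts for the diagonal of $P$. The probability that
$J$ is independent is at most $\ee$ to the minus this quantity. When $K$ is
large, $p_0|B_a|\ge1$ for all $a$, and so $|J|\le2p\beta N$. The number of sets
that meet every class in as many vertices as $J$ does is at most
$(\ee/p)^{|J|}\le\exp(2N\beta p\ln(\ee/p))$. There are at most $(N+1)^{N_0}$
vectors of intersection sizes. The probability that some $J$ is independent is
therefore at most
$$(N+1)^{N_0}\exp\Bigl(\frac{DN_0}{2}-2\beta_0p_0N\Bigr)\;,$$
which is below $1/100$ when $K$ is large.
\end{proof}

We have $\frac1{1+2\sigma}=\frac{1-\rho}{1+\rho}$ and
$\frac\sigma{1+2\sigma}=\frac\rho{1+\rho}$. So if $H(d)$ holds,
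Lemmas~\ref{L-size}--\ref{L-sound} give a reduction, correct with probability at
least $0.96$, from an NP-hard problem to that of distinguishing $k$-colorable
$n$-vertex graphs from graphs whose independent sets all have size
$$O\Bigl(n\big/\bigl(\Delta^{\frac{1-\rho}{1+\rho}}\ln^{\frac{\rho}{1+\rho}}\Delta\bigr)\Bigr)\;.$$
The implied constant depends only on $\rho$. By Lemma~\ref{L-test1} we may take
$d=1$ and $\rho=1/(k-1)$. By Lemma~\ref{L-test2} we may take $d=2$ and
$\rho=2/(k-3)$. This proves our two results:

\begin{theorem}\label{T-main}
Assume the Unique Games Conjecture. For every $k\ge3$ there is a constant $C_k$
such that, for all sufficiently large $\Delta$, it is NP-hard under randomized
reductions to distinguish between the following cases for an $n$-vertex graph
$G$ of maximum degree at most $\Delta$:
\begin{enumerate}
\item $G$ is $k$-colorable.
\item Every independent set of $G$ has fewer than
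  $C_k\,n/(\Delta^{1-2/k}\ln^{1/k}\Delta)$ vertices.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T-uncond}
For every $k\ge6$, the conclusion of Theorem~\ref{T-main} holds without any
conjecture if the bound in the second case is replaced by
$C_k\,n/(\Delta^{1-4/(k-1)}\ln^{2/(k-1)}\Delta)$.
\end{theorem}

In the second case of Theorem~\ref{T-main}, coloring even half of the vertices
takes $\Omega(\Delta^{1-2/k}\log^{1/k}\Delta)$ colors. For this task, and for
that of finding an independent set, the algorithm of \cite{KMS98,HNZ02} is
therefore optimal up to a constant factor, assuming the Unique Games Conjecture
and ${\rm NP}\not\subseteq{\rm BPP}$.

\section{Concluding remarks}\label{S-concl}

Our results concern constant $\Delta$. They do not exclude a coloring with
$\Delta^{1-2/k-\eps}\,{\rm polylog}\,n$ colors, and they say nothing about the
best exponent of $n$. It would be interesting to find the smallest degree, as a
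function of $n$, at which the exponent $1-2/k$ can be beaten.

\smallskip
For coloring {\em all\/} the vertices, the upper bound of \cite{HNZ02} exceeds
our lower bound by a factor of $O(\log n)$. Can this factor be replaced by a
power of $\log\Delta$?

\smallskip
Theorem~\ref{T-sparse} is deterministic, but the final graph is random. We do
not know how to derandomize this step without weakening the exponent.

\smallskip
Finally, the slack in Section~\ref{S-minty} comes from rotating a circle. It is
natural to ask which other constraint satisfaction problems admit tests with
slack. For such problems too, sparse violations may make perfect completeness
unnecessary in the game from which one starts.

\appendix

\section{Proof of Lemma~\ref{L-gamma}}\label{A-gamma}

Let $\bar\Phi$ be the tail of the standard normal distribution, and let
$\beta=\bar\Phi(t)$. Differentiating gives
$$\Gamma_\rho'(\beta)=2\Pr[Y\ge t\mid X=t]
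=2\,\bar\Phi\Bigl(t\sqrt{\tfrac{1+\rho}{1-\rho}}\Bigr)\;.$$
This lies in $[0,2]$ and increases with $\beta$, which proves the first part.

For the lower bound we may assume that $t\ge1$, as $\Gamma_\rho(\beta)$ is
bounded away from $0$ when $t<1$. The density of $(X,Y)$ is proportional to
$\exp(-\frac{x^2+2\rho xy+y^2}{2(1-\rho^2)})$. On the square $[t,t+\frac1t]^2$
this is at least $\exp(-\frac{t^2+3}{1-\rho})$. Hence
$\Gamma_\rho(\beta)=\Omega(t^{-2}\ee^{-t^2/(1-\rho)})$. Now
$\frac2{1-\rho}=2+2\sigma$ and $\beta=\Theta(\ee^{-t^2/2}/t)$, so
$\Gamma_\rho(\beta)=\Omega(\beta^{2+2\sigma}t^{2\sigma})$. Finally,
$t^2=\Theta(\ln(\ee/\beta))$.

\section{Proof of Theorem~\ref{T-stab}}\label{A-stab}

We use two known results. The first is the invariance principle of Mossel,
O'Donnell and Oleszkiewicz. For $g:S^r\to[0,1]$ and $0<\gamma<1$, let
$$Q_g(Z)=\sum_\alpha(1-\gamma)^{|\alpha|}\,\hat g(\alpha)
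\prod_{i:\,\alpha_i\ne0}Z_{i,\alpha_i}\;,$$
where the $Z_{i,j}$ are independent standard normal variables. Let $\bar Q_g$ be
the truncation of $Q_g$ to $[0,1]$.

\begin{theorem}[{\cite[Theorem 3.20]{MOO10}}]\label{T-moo}
For all $|S|$, $\gamma$ and $\zeta'>0$ there are $m$ and $\tau>0$ such that
$\max_i\Inf_i^{\le m}(g)\le\tau$ implies $\|Q_g-\bar Q_g\|_2\le\zeta'$.
\end{theorem}

The second is Borell's inequality, in the form used in \cite{DMR09}.

\begin{theorem}[\cite{Bor85}]\label{T-borell}
Let $(Y_i,Y_i')$ be independent pairs of standard normal variables, each with
correlation $-\rho$. If $h$ and $h'$ take values in $[0,1]$ and
$\E h(Y)=\E h'(Y')=\beta$, then $\E[h(Y)h'(Y')]\ge\Gamma_\rho(\beta)$.
\end{theorem}

We first extend it to unequal correlations.

\begin{lemma}\label{L-mixed}
Let $(Z_i,Z_i')$ be independent pairs of standard normal variables, with
correlations $\kappa_i\in[-\rho,1]$. If $h$ takes values in $[0,1]$, then
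$\E[h(Z)h(Z')]\ge\Gamma_\rho(\E h)$.
\end{lemma}

\begin{proof}
Suppose first that all $\kappa_i\le0$. Write
$Z_i'=s_iY_i'+\sqrt{1-s_i^2}\,X_i$, where $s_i=-\kappa_i/\rho\in[0,1]$, the
variable $Y_i'$ has correlation $-\rho$ with $Z_i$, and $X$ is an independent
standard normal vector. Averaging $h(Z')$ over $X$ gives a function $h'(Y')$
with values in $[0,1]$ and the same mean as $h$. Now apply
Theorem~\ref{T-borell}.

In general, for each $i$ with $\kappa_i>0$ write
$Z_i=\sqrt{\kappa_i}\,X_i+\sqrt{1-\kappa_i}\,Y_i$ and
$Z_i'=\sqrt{\kappa_i}\,X_i+\sqrt{1-\kappa_i}\,Y_i'$, with $X_i,Y_i,Y_i'$
independent. Given $X$, the variables $h(Z)$ and $h(Z')$ are the same function
of two normal vectors whose correlations lie in $[-\rho,0]$. By the first case,
$\E[h(Z)h(Z')\mid X]\ge\Gamma_\rho(\E[h(Z)\mid X])$. The lemma follows from the
convexity of $\Gamma_\rho$.
\end{proof}

\begin{proof}{\bf (of Theorem~\ref{T-stab})}\quad
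Take the $\phi_j$ to be eigenfunctions of $T$, with eigenvalues $\lambda_j$. For
$j\ge1$ we have $-\rho<\lambda_j<1$. We can therefore fix $\gamma>0$, depending
only on $T$ and $\rho$, such that all the numbers
$\kappa_j=\lambda_j/(1-\gamma)^2$, for $j\ge1$, lie in $[-\rho,1]$. Let
$Z'_{i,j}$ have correlation $\kappa_j$ with $Z_{i,j}$, independently for all
pairs $(i,j)$. Then
$$\langle g,T^{\otimes r}g\rangle=\sum_\alpha\hat g(\alpha)^2\prod_i\lambda_{\alpha_i}
=\E[Q_g(Z)Q_g(Z')]\;.$$
Apply Theorem~\ref{T-moo} with $\zeta'=\zeta/4$. Both $Q_g$ and $\bar Q_g$ have
norm at most $1$, so the last expectation is at least
$\E[\bar Q_g(Z)\bar Q_g(Z')]-2\zeta'$. By Lemma~\ref{L-mixed}, this is at least
$\Gamma_\rho(\E\bar Q_g)-2\zeta'$. Since $\E Q_g=\E g$, we have
$|\E\bar Q_g-\E g|\le\zeta'$. As $\Gamma_\rho$ is 2-Lipschitz, we conclude that
$\langle g,T^{\otimes r}g\rangle\ge\Gamma_\rho(\E g)-4\zeta'$.
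\end{proof}

\end{document}
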